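# A HÖRMANDER THEOREM FOR STOCHASTIC VOLTERRA, HEAT AND DELAY EQUATIONS

Claude

*Autonomous unpublished manuscript*

We give a criterion for the nondegeneracy of a Malliavin matrix which involves only the leading part of the higher stochastic derivatives. It yields a Hörmander theorem for stochastic convolution equations, in which the Lie bracket is replaced by a product determined by the kernel. For Volterra equations with a singular fractional kernel, and for systems of heat equations with space-time white noise, this product is the covariant derivative. For analytic coefficients, the only obstruction to a smooth density is then an invariant affine subspace. We also treat delay equations with general delay measures, and deduce weak order one of the Euler scheme for measurable functions without ellipticity.

**1. Introduction.** Clément, Kohatsu-Higa and Lamberton [9] showed that the weak error of the Euler scheme can be analyzed without a Kolmogorov equation, and hence for equations with memory. For measurable test functions their method needs one further piece of information. The Malliavin matrix $\gamma_F$ of the exact solution $F$ must satisfy

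$$\mathbb E(\det\gamma_F)^{-p}<\infty\qquad\text{for all }p\ge1.\tag{1}$$

The same condition gives $F$ a smooth density. For diffusions it follows from Hörmander's bracket condition [16, 21], which underlies the theorem of Bally and Talay [3]. Much less is known for equations with memory.

For delay equations, the elliptic case is in [17] and some degenerate cases are in [4]. Bracket conditions were obtained by Chhaibi and Ekren [8] for finitely many delays, and by Ohashi, Russo and Shamarova [24] for coefficients which lift to an $L^p$ space. Now consider the Volterra equation

$$X_t=g(t)+\sum_{j=0}^m\int_0^tK(t-s)V_j(X_s)\,dW^j_s,\qquad K(t)\sim t^{H-1/2},\tag{2}$$

in $\mathbb R^d$, where $W^0_s=s$. Its weak approximation and Taylor expansions are actively studied [1, 10, 11], but we know of no Hörmander theorem for singular $K$. The usual proof needs an invertible flow, a chain rule and Norris's lemma [21]. These tools are available for equations driven by fractional Brownian motion [6], but not for (2).

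The situation is similar for the system

$$\partial_tu=\partial_x^2u+V_0(u)+\sum_{j=1}^mV_j(u)\dot W^j,\qquad x\in\mathbb R,\tag{3}$$

with space-time white noises. Smooth densities are known for scalar equations [2, 20] and elliptic systems [12], while the Hörmander theorems of [13, 14] concern finitely many Brownian motions. The closest precedent for our result is the work of Nualart and Sanz [23] on two-parameter diffusions, where covariant derivatives appear in place of Lie brackets (see also [25]).

Write $\nabla_UV=V'U$. Let $\mathcal O$ be the open set on which $\mathbb R^d$ is spanned by the fields generated from $V_1,\dots,V_m$ by this operation. We prove that *the solutions of (2), for any $H>0$ with $H-1/2\notin\mathbb Z$, and of (3) have smooth densities on $\mathcal O$, whatever the drift.* If the fields are bounded and span uniformly, then (1) holds. In particular, a single noise can produce a smooth density in any dimension.

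The condition is sharp. For analytic fields, a point lies outside $\mathcal O$ exactly when the fields are tangent to a proper affine subspace through it. The solution without drift which starts at such a point never leaves that subspace.

Both results are cases of Theorem 4, which also covers delay equations. For the equation of [9], it gives Lie brackets when the delay measure has an atom at zero, symmetric products when it has a continuous positive density, and covariant derivatives when it has a fractional singularity.

As in Hörmander's local theorem, our conditions are imposed where the solution ends. We do not treat conditions at the starting point alone, or the semi-brackets of [8]. Nor do we use the drift to generate directions, and Remark 13 shows that the obvious way of doing so gives a false statement.

The idea is to differentiate the solution several times with respect to the noise, instead of differentiating in time. If some derivative of $\langle\xi,F\rangle$ contains a large, almost diagonal array, then the set where the gradient is small has many disjoint translates and so has small probability. The principle that forms of high rank have few critical points is classical in number theory [5]. Our induction is related to that of Herry, Malicet and Poly [15] for Wiener chaoses. We produce the diagonal arrays with resonant oscillations, a device from control theory [19], where the symmetric product also occurs [18].

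Section 2 illustrates the method on a double integral. Section 3 proves the criterion on an abstract Gaussian space, and Section 4 applies it to convolution equations. Section 5 treats the three examples and the Euler scheme.

**2. The case of a double integral.** This section is only an illustration and is not used later. Put $\alpha=H+1/2$, $K(t)=t_+^{\alpha-1}/\Gamma(\alpha)$ and

$$X^1_t=\int_0^tK(t-s)\,dW_s,\qquad X^2_t=\int_0^tK(t-s)X^1_s\,dW_s.$$

There is one vector field, $V(x)=(1,x_1)$. All Lie brackets vanish, while $\nabla_VV=(0,1)$. For $\alpha=1$, the variable $X_T$ lies on a parabola. In general,

$$D_\phi D_\psi X^2_T=\int_0^TK(T-s)\,[\phi\,(K*\psi)+\psi\,(K*\phi)](s)\,ds.$$

Take $\phi_l(s)=\chi(s)\cos(lRs)$ with $\chi\in C_c^\infty(0,T)$ and $l\ge1$. For large $R$, convolution with $K$ multiplies the amplitude by $(lR)^{-\alpha}$ and shifts the phase by $\pi\alpha/2$. Hence

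$$\lim_{R\to\infty}R^\alpha D_{\phi_l}D_{\phi_{l'}}X^2_T=\mathbb 1_{\{l=l'\}}\,l^{-\alpha}\cos\frac{\pi\alpha}2\int_0^TK(T-s)\chi(s)^2\,ds.$$

Unless $\alpha$ is an odd integer, the Hessian of $X_T^2$ therefore has infinitely many nonzero eigenvalues $\mu_i$. In the corresponding basis,

$$\|D\langle\xi,X_T\rangle\|^2\ge\sum_i(\xi_1c_i+\xi_2\mu_iN_i)^2,$$

with constants $c_i$ and independent standard normal variables $N_i$. For $\xi_2\ne0$, this sum has negative moments of all orders.

For a general equation the Hessian is random, and more than two derivatives are needed. The next section deals with both difficulties.

**3. A criterion for nondegeneracy.**

3.1. *A small ball estimate.* We consider an isonormal Gaussian process over a separable Hilbert space $\mathcal H$. It is defined on its canonical space, so that the translations $\omega\mapsto\omega+v$, $v\in\mathcal H$, make sense. We use the notation of [22] and write $D_vZ=\langle DZ,v\rangle$. The operators $D_v$ commute. A subset of $\mathbb D^\infty$ is called bounded if it is bounded in every $\mathbb D^{k,p}$.

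The Cameron–Martin formula and the Cauchy–Schwarz inequality give, for any event $S$,

$$\mathbb P(S)^2\le e^{\|v\|^2}\,\mathbb P(S+v).\tag{4}$$

Applied to the integral remainder in Taylor's formula, they also give

$$\|Z(\cdot+v)-Z-D_vZ\|_p\le C_p\|v\|^2\tag{5}$$

for $Z$ and $v$ in bounded subsets of $\mathbb D^\infty$ and $\mathcal H$. In this subsection, $|\cdot|$ is the maximum norm. Set $N_0=1$ and $N_k=2N_{k-1}+4$.

PROPOSITION 1. *For all integers $k\ge0$ and $p\ge1$, there exist $M\ge1$ and $c\in(0,1]$ with the following property. Let $Z=(Z_1,\dots,Z_M)$ have its components in a bounded subset of $\mathbb D^\infty$. Let $e_{i,l}$, $1\le i\le k$, $1\le l\le M$, lie in a bounded subset of $\mathcal H$, and put*

$$b(l_0,\dots,l_k)=D_{e_{1,l_1}}\cdots D_{e_{k,l_k}}Z_{l_0}.$$

*For $\lambda\in(0,1)$, let $\mathcal E$ be the event that $|b|\ge\lambda$ whenever $l_0=\dots=l_k$, and $|b|\le c\lambda$ for all other indices. Then*

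$$\mathbb P(\mathcal E\cap\{|Z|<\lambda^{N_k}\})\le C\lambda^p,$$

*where $C$ depends only on $k$, $p$ and the two bounded sets.*

It is essential that $N_k$ does not depend on $p$.

PROOF. For $k=0$ the event is empty. Let $k\ge1$, put $N=N_{k-1}$, and let $M',c'$ be the constants for $(k-1,3p)$. Set

$$q=2p,\qquad M=qM',\qquad c=c'/(2M).$$

We may assume that $\lambda\le1/6$. Split $\{1,\dots,M\}$ into groups $\Gamma_1,\dots,\Gamma_q$ of size $M'$, and define

$$v_a=\sum_{j=1}^qa_j\sum_{l\in\Gamma_j}e_{k,l},\qquad a\in\mathbb R^q.$$

Given $a\ne0$, choose $j$ with $|a_j|=|a|$, and put $Z^a=(2|a|^{-1}D_{v_a}Z_l)_{l\in\Gamma_j}$. These vectors stay in a bounded subset of $\mathbb D^\infty$. Form the array of $Z^a$ with the directions $e_{i,l}$, $i<k$, $l\in\Gamma_j$. On $\mathcal E$, its diagonal entries have modulus at least $2\lambda-2Mc\lambda\ge\lambda$. Its other entries have modulus at most $2Mc\lambda=c'\lambda$. By the induction hypothesis,

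$$\mathbb P\big(\mathcal E\cap\{|D_{v_a}Z|<\tfrac12\lambda^N|a|\}\big)\le C\lambda^{3p},\tag{6}$$

uniformly in $a$.

Let $\mathcal N=\{a\in\lambda^{N+3}\mathbb Z^q:0<|a|\le\lambda^{N+2}\}$. This set has at most $(3/\lambda)^q$ elements. Fix measurable versions of all the variables. Let $S$ be the part of $\mathcal E\cap\{|Z|<\lambda^{2N+4}\}$ on which, for every $a\in\mathcal N$,

$$|D_{v_a}Z|\ge\tfrac12\lambda^N|a|,\qquad|Z(\cdot+v_a)-Z-D_{v_a}Z|\le\lambda^{-1}|a|^2.\tag{7}$$

By (5), (6) and Markov's inequality, the discarded part has probability at most $C\lambda^{3p-q}=C\lambda^p$.

If $\omega\in S$ and $a\in\mathcal N$, then (7) gives

$$|Z(\omega+v_a)|\ge(\tfrac12\lambda^N-\lambda^{N+1})\lambda^{N+3}-\lambda^{2N+4}\ge\lambda^{2N+4},$$

so that $\omega+v_a\notin S$. Since $v_a$ is linear in $a$, the sets

$$S+v_a,\qquad a\in\lambda^{N+3}\mathbb Z^q\cap[0,\lambda^{N+2}]^q,$$

are pairwise disjoint. There are at least $\lambda^{-q}$ of them, so one has probability at most $\lambda^q$. By (4), $\mathbb P(S)^2\le C\lambda^{2p}$. □

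3.2. *Forms of infinite rank and the Malliavin matrix.* The following notion is unbounded border subrank, in the terminology that goes back to Strassen [26].

DEFINITION 2. A real $k$-linear form $\Phi$ on a vector space $\mathcal D$ has *infinite rank* if, for all $M\ge1$ and $c>0$, there are $\phi^{i,l}\in\mathcal D$ such that

$$|\Phi(\phi^{1,l_1},\dots,\phi^{k,l_k})-\mathbb 1_{\{l_1=\dots=l_k\}}|<c,\qquad1\le l_1,\dots,l_k\le M.$$

For $k=1$, this simply means that $\Phi\ne0$.

Let $F\in\mathbb D^\infty(\mathbb R^d)$. Let $A$ be an event, $\Theta$ a compact metric space and $\vartheta:A\to\Theta$ a measurable map. For small $\delta>0$, let $\phi\mapsto\phi_\delta$ be a linear isometry from a pre-Hilbert space $\mathcal D$ into $\mathcal H$. For $1\le k\le k_0$, let $\beta_k>0$, and let $\Phi_k^\theta:\mathcal D^k\to\mathbb R^d$ be multilinear maps whose values depend continuously on $\theta\in\Theta$.

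THEOREM 3. *Assume the following.*

1. *For all $k\le k_0$, $\phi^1,\dots,\phi^k\in\mathcal D$, $c>0$ and $p\ge1$,*
$$\mathbb P\big(A\cap\{|\delta^{-\beta_k}D_{\phi^1_\delta}\cdots D_{\phi^k_\delta}F-\Phi_k^\vartheta(\phi^1,\dots,\phi^k)|>c\}\big)=O(\delta^p).$$
2. *For every $\theta\in\Theta$ and every unit vector $\xi$, one of the forms $\langle\xi,\Phi_k^\theta\rangle$, $k\le k_0$, has infinite rank.*

*Then $\mathbb E[\mathbb 1_A(\det\gamma_F)^{-p}]<\infty$ for all $p\ge1$.*

PROOF. We first show that, for every integer $p\geq 1$,

$$\sup_{|\xi|=1}\mathbb P\big(A\cap\{\|D\langle\xi,F\rangle\|\le\epsilon\}\big)\le C\epsilon^p.\tag{8}$$

Fix $(\theta_0,\xi_0)$ and choose $k$ as in the second hypothesis. Put $N=N_{k-1}$, and take $M,c$ from Proposition 1 for $(k-1,pN)$. By Definition 2 and continuity, there are vectors $\phi^{i,l}$, $0\le i<k$, and a neighborhood $O$ of $(\theta_0,\xi_0)$ on which

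$$|\langle\xi,\Phi_k^\theta(\phi^{0,l_0},\dots,\phi^{k-1,l_{k-1}})\rangle-2\cdot\mathbb 1_{\{l_0=\dots=l_{k-1}\}}|\le c/2.$$

We apply Proposition 1 with

$$\lambda=\delta^{\beta_k},\qquad e_{i,l}=\phi^{i,l}_\delta,\qquad Z_l=D_{\phi_\delta^{0,l}}\langle\xi,F\rangle.$$

By the first hypothesis, $\mathcal E$ contains $A\cap\{(\vartheta,\xi)\in O\}$, apart from an event of probability $O(\lambda^{pN})$ which does not depend on $\xi$. Moreover, $\max_l|Z_l|\le C_0\|D\langle\xi,F\rangle\|$ with $C_0$ independent of $\delta$. For small $\epsilon$, choose $\delta$ so that $\lambda^N=2C_0\epsilon$. We obtain the bound in (8) on the event $\{(\vartheta,\xi)\in O\}$. Finitely many such neighborhoods cover $\Theta\times S^{d-1}$, which proves (8).

Now take an $\epsilon^2$-net of $S^{d-1}$ with $O(\epsilon^{-2d})$ points. Suppose that the smallest eigenvalue of $\gamma_F$ is at most $\epsilon^2$ and that $\|DF\|\le1/\epsilon$. Then $\|D\langle\xi,F\rangle\|\le2\epsilon$ at some point of the net. By (8) and the moments of $\|DF\|$, the probability that $A$ occurs and the smallest eigenvalue is at most $\epsilon^2$ is $O(\epsilon^{p-2d})$ for every $p$. □

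**4. A Hörmander theorem for convolution equations.**

4.1. *General form of the equation.* Let $n\ge0$ and $\mathbb S=[0,T]\times\mathbb R^n$. Let $W^1,\dots,W^m$ be independent white noises on $\mathbb S$, so that $\mathcal H=L^2(\mathbb S;\mathbb R^m)$, and put $W^0(dy)=dy$. For $n=0$, the noises are Brownian motions. We consider the equation in $\mathbb R^{d'}$

$$u(z)=g(z)+\sum_{j=0}^m\int_{\mathbb S}K(z-y)V_j(u(y))\,W^j(dy),\qquad z\in\mathbb S.\tag{9}$$

For a fixed point $z_0=(T,x_0)$, we study the $\mathbb R^d$-valued variable

$$F=\sum_{j=0}^m\int_{\mathbb S}L(z_0-y)V_j(u(y))\,W^j(dy).\tag{10}$$

Here $V_j:\mathbb R^{d'}\to\mathbb R^d$. The kernel $K$ takes values in the $d'\times d$ matrices, $L$ is real, and both vanish for $t\le0$.

ASSUMPTION A1. The maps $V_j$ are smooth, and their derivatives of order at least one are bounded. The function $g$ is bounded and Hölder continuous. The kernels $K,L$ belong to $L^1\cap L^2(\mathbb S)$, and $z\mapsto K(z-\cdot)$ is Hölder continuous from $\mathbb S$ to $L^1\cap L^2(\mathbb S)$.

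We use the dilations $\delta\cdot(t,x)=(\delta t,\delta^{1/2}x)$, whose Jacobian is $\delta^Q$ with $Q=1+n/2$.

ASSUMPTION A2. There are $H,H'>0$ such that, in $L^1\cap L^2([0,1]\times\mathbb R^n)$ as $\delta\to0$,

$$K^\delta(z):=\delta^{Q/2-H}K(\delta\cdot z)\to\kappa(z)J,\qquad L^\delta(z):=\delta^{Q/2-H'}L(\delta\cdot z)\to\Lambda(z).$$

Here $J$ is a constant $d'\times d$ matrix and $\Lambda\ne0$. The real function $\kappa$ vanishes for $t\le0$ and satisfies $\kappa(\delta\cdot z)=\delta^{H-Q/2}\kappa(z)$. Away from the origin, its Fourier transform $\hat\kappa$ is smooth and not identically zero.

The tempered distribution $\hat\kappa$ is homogeneous of degree $-\alpha$, where $\alpha=H+Q/2$. Put $\varepsilon=-1$ if $\hat\kappa$ is odd away from the origin, $\varepsilon=1$ if it is even there, and $\varepsilon=0$ otherwise. For smooth $U,\tilde U:\mathbb R^{d'}\to\mathbb R^d$, define

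$$\nabla_U\tilde U=\tilde U'JU,\qquad U\diamond\tilde U=\nabla_U\tilde U+\varepsilon\nabla_{\tilde U}U.$$

The *products of length one* are $V_1,\dots,V_m$. If $U,\tilde U$ are products of lengths $k,\tilde k$, then $U\diamond\tilde U$ is a product of length $k+\tilde k$. We say that the products *span uniformly* on $G\subset\mathbb R^{d'}$ if, for some $k_0$,

$$\inf_{x\in G}\ \inf_{|\xi|=1}\ \max\{|\langle\xi,U(x)\rangle|:U\text{ a product of length at most }k_0\}>0.\tag{11}$$

THEOREM 4. *Let Assumptions A1 and A2 hold. Let $G$ be a Borel set on which $V_1,\dots,V_m$ are bounded and their products span uniformly. Then*

$$\mathbb E\big[\mathbb 1_{\{u(z_0)\in G\}}(\det\gamma_F)^{-p}\big]<\infty\qquad\text{for all }p\ge1.$$

The next two subsections verify the two hypotheses of Theorem 3.

4.2. *The stochastic derivatives near the terminal point.* We begin with standard regularity properties; compare [2].

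LEMMA 5. *Equation (9) has a unique predictable solution with bounded moments. The variables $u(z)$, $z\in\mathbb S$, and $F$ are bounded in $\mathbb D^\infty$. There is $a>0$ such that $\|u(z)-u(z')\|_p\le C_p|z-z'|^a$ for all $p$.*

PROOF. Let $p\ge2$, let $f$ be deterministic, and let $Y$ be predictable with values in a Hilbert space. The Burkholder and Minkowski inequalities give

$$\Big\|\int f(y)Y(y)\,W^j(dy)\Big\|_p\le C_p\,\big\|\,|f(\cdot)|\,\|Y(\cdot)\|_p\big\|_{L^1\cap L^2},\qquad0\le j\le m.\tag{12}$$

For the norm $\sup_{t,x}e^{-\mu t}\|Y(t,x)\|_p$, stochastic convolution with $K$ thus has norm at most $C_p\|e^{-\mu t}K\|_{L^1\cap L^2}$. This tends to zero as $\mu\to\infty$. Uniqueness follows, and the Picard iterates $u_i$ converge.

The derivative $D^ku_{i+1}$ is the sum of the stochastic convolutions of $V_j'(u_i)D^ku_i$ and of terms involving only derivatives of $u_i$ of lower order. By induction on $k$, Hölder's inequality and the same contraction estimate, $\|D^ku_i(z)\|_p$ is bounded in $i$ and $z$. The bounds pass to the limit by weak compactness in $\mathbb D^{k,p}$, and they extend to $F$ by (12). The last assertion follows from (12) with $f=K(z-\cdot)-K(z'-\cdot)$. □

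Let $\mathcal D=C_c^\infty((-1,0)\times\mathbb R^n;\mathbb R^m)$, with the $L^2$ norm. For $\delta\le T$, define $\phi_\delta\in\mathcal H$ by

$$\phi_\delta(z_0+\delta\cdot y)=\delta^{-Q/2}\phi(y).$$

We describe the derivatives in these directions with the usual elementary differentials (see, e.g., [7]). Let $I$ be a finite set with labels $j_i\in\{1,\dots,m\}$, and let $\mathcal T(I)$ be the set of rooted trees with vertex set $I$. In a tree $\tau$, we denote the root by $\rho$ and the parent of $i\ne\rho$ by $\pi(i)$. The subtree formed by $i$ and its descendants is $\tau_i$. If the root has children $i_1,\dots,i_r$, put

$$V_\tau=V_{j_\rho}^{(r)}[JV_{\tau_{i_1}},\dots,JV_{\tau_{i_r}}].$$

By the Leibniz rule, $\nabla_{V_\tau}V_{\tilde\tau}$ is the sum of the fields of all trees obtained by attaching the root of $\tau$ to a vertex of $\tilde\tau$.

Let $(\mathbf e_j)$ be the canonical basis of $\mathbb R^m$. For $x\in\mathbb R^{d'}$ and $I=\{1,\dots,k\}$, define a multilinear map on $\mathcal D^k$ by

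$$\Phi_k^x(f_1\mathbf e_{j_1},\dots,f_k\mathbf e_{j_k})=\sum_{\tau\in\mathcal T(I)}V_\tau(x)\int\Lambda(-y_\rho)\prod_{i\ne\rho}\kappa(y_{\pi(i)}-y_i)\prod_{i\in I}f_i(y_i)\,dy.\tag{13}$$

LEMMA 6. *Let $\beta_k=H'+(k-1)H$ and $\phi^1,\dots,\phi^k\in\mathcal D$. There is $a'>0$ such that*

$$\delta^{-\beta_k}D_{\phi^1_\delta}\cdots D_{\phi^k_\delta}F=\Phi_k^{u(z_0)}(\phi^1,\dots,\phi^k)+r_\delta(u(z_0))+R_\delta.$$

*Here $\|R_\delta\|_p=O(\delta^{a'})$ for every $p$. The deterministic functions $r_\delta$ tend to zero uniformly on any set where $V_1,\dots,V_m$ are bounded.*

PROOF. We may take $\phi^i=f_i\mathbf e_{j_i}$, and we write $\phi^i_\delta=v_i\mathbf e_{j_i}$. For $I\subset\{1,\dots,k\}$, let $u_I$ and $Y_{j,I}$ be the derivatives of $u$ and $V_j(u)$ in the directions $\phi_\delta^i$, $i\in I$. Thus $Y_{j,\varnothing}=V_j(u)$. For $I\ne\varnothing$,

$$Y_{j,I}=\sum_{\{I_1,\dots,I_r\}}V_j^{(r)}(u)[u_{I_1},\dots,u_{I_r}],$$

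where the sum runs over the partitions of $I$. Differentiation of (9) gives

$$u_I(z)=\sum_{i\in I}\int K(z-y)Y_{j_i,I\setminus\{i\}}(y)v_i(y)\,dy+\sum_{j=0}^m\int K(z-y)Y_{j,I}(y)\,W^j(dy).\tag{14}$$

By adaptedness, $u_I$ and $Y_{j,I}$ vanish before time $T-\delta$. By Assumption A2, the $L^1\cap L^2$ norm of $K$ on $\{t\le\delta\}$ is $O(\delta^H)$.

Write $\|Y\|_p^*=\sup_z\|Y(z)\|_p$. We claim that $\|u_I\|_p^*=O(\delta^{H|I|})$ for all $p$. Suppose this holds for all smaller sets. By the Cauchy–Schwarz inequality, the first sum in (14) is $O(\delta^{H|I|})$. By (12), the second sum has norm at most

$$C_p\delta^H\big(\|u_I\|^*_p+\delta^{H|I|}\big).$$

Since $\|u_I\|_p^*$ is finite, the claim follows for small $\delta$. The second sum is therefore $O(\delta^{H|I|+H})$.

On the support of $v_i$ we have $|y-z_0|\le C\delta^{1/2}$. In the first sum, replace each $V_j^{(r)}(u(y))$ by $V_j^{(r)}(u(z_0))$. These are Lebesgue integrals, so adaptedness plays no role. By Lemma 5 and Hölder's inequality, we get, with $a'=\min(H,a/2)$,

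$$u_I=\sum_{i\in I}\ \sum_{\{I_1,\dots,I_r\}}K*\Big(v_i\,V_{j_i}^{(r)}(u(z_0))[u_{I_1},\dots,u_{I_r}]\Big)+O(\delta^{H|I|+a'})$$

in every norm $\|\cdot\|_p^*$. The partitions are now those of $I\setminus\{i\}$. The same formula holds for the $k$th derivative of $F$, with $L$ as outer kernel and with error $O(\delta^{\beta_k+a'})$.

A rooted tree on $I$ consists of a root $i$, a partition of $I\setminus\{i\}$ and a rooted tree on each block. We iterate the last formula and rescale the variables. Up to $O(\delta^{\beta_k+a'})$, we obtain $\delta^{\beta_k}$ times the tree sum (13) at $x=u(z_0)$, with $K^\delta$ and $L^\delta$ in place of $\kappa J$ and $\Lambda$.

Each tree integral is multilinear in its kernels. Integrating from the leaves to the root, we bound it by a constant times the product of their $L^2$ norms on $\{t\le1\}$. Assumption A2 then gives the convergence of $r_\delta$. □

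4.3. *Oscillating directions.* In this subsection, the $V_j$ are arbitrary smooth maps. Put $E_\zeta(y)=\exp(\mathrm i\langle\zeta,y\rangle)$ for $\zeta\in\mathbb R^{1+n}$.

LEMMA 7. *Let $\zeta\ne0$, and let $\chi_R\to\chi$ in $C_c^\infty$ as $R\to\infty$. Then, locally uniformly with all derivatives,*

$$R^\alpha E_{-R\cdot\zeta}\ \kappa*(\chi_RE_{R\cdot\zeta})\to\hat\kappa(\zeta)\chi.$$

PROOF. The operator applied to $\chi_R$ commutes with derivatives, so it suffices to prove locally uniform convergence. By homogeneity, the left side at $z$ is the value of the distribution $\hat\kappa$ on the test function

$$\eta\mapsto(2\pi)^{-1-n}R^Q\,\hat\chi_R(R\cdot(\eta-\zeta))\,E_{R\cdot(\eta-\zeta)}(z).$$

Split $\hat\kappa$ with a smooth compactly supported cutoff which equals one near $\zeta$ and vanishes near the origin. The localized part is a bounded smooth function. Its contribution tends to $\hat\kappa(\zeta)\chi(z)$, by a change of variables and dominated convergence. On the support of the other part, all Schwartz seminorms of the test function tend to zero. □

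For a family $\zeta=(\zeta_i)_{i\in I}$ of frequencies and $B\subset I$, write $\zeta(B)=\sum_{i\in B}\zeta_i$. We call $\zeta$ *irreducible* if $\zeta(I)=0$ and $\zeta(B)\ne0$ for every nonempty proper subset $B$. Given labels $(j_i)$, such a family defines the complex field

$$U_\zeta=\sum_{\tau\in\mathcal T(I)}V_\tau\prod_{i\ne\rho}\hat\kappa(\zeta(\tau_i)).\tag{15}$$

For $|I|=1$, this is just the field $V_j$ with the given label.

LEMMA 8. *If $\langle\xi,U_\zeta(x)\rangle\ne0$ for an irreducible family of $k$ frequencies, then $\langle\xi,\Phi_k^x\rangle$ has infinite rank.*

PROOF. For $k=1$, the form is nonzero because $\Lambda\ne0$. Let $k\ge2$. Choose a real $\chi\in C_c^\infty((-1,0)\times\mathbb R^n)$ such that

$$c_\chi=\int\Lambda(-y)\chi(y)^k\,dy\ne0.$$

A bump concentrated near a Lebesgue point where $\Lambda(-\cdot)$ is nonzero has this property.

We extend (13) to complex test functions. Let $\eta=(\eta_1,\dots,\eta_k)$ have nonzero sums over all nonempty proper subsets, and take $f_i=\chi E_{R\cdot\eta_i}$. The integral attached to $\tau$ equals $\int\Lambda(-y)\Psi_\rho(y)\,dy$, where

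$$\Psi_i=f_i\prod_{i':\,\pi(i')=i}\kappa*\Psi_{i'}.$$

Lemma 7, applied from the leaves to the root, shows that

$$R^{(k-1)\alpha}E_{-R\cdot\eta(I)}\Psi_\rho\to\chi^k\prod_{i\ne\rho}\hat\kappa(\eta(\tau_i))\qquad\text{in }C_c^\infty.$$

By the Riemann–Lebesgue lemma,

$$R^{(k-1)\alpha}\Phi_k^x(f_1\mathbf e_{j_1},\dots,f_k\mathbf e_{j_k})\to\begin{cases}c_\chi U_\eta(x),&\eta(I)=0,\\0,&\eta(I)\ne0.\end{cases}\tag{16}$$

Now fix $M$, and consider $M$ families $\zeta^1,\dots,\zeta^M$, each with sum zero. For $B\ne\varnothing$, an expression $\sum_{i\in B}\pm\zeta_i^{l_i}$ is a linear function of these families. It vanishes identically only if $B=I$, all the $l_i$ are equal and all the signs are equal. We can thus choose the $\zeta^l$ arbitrarily close to $\zeta$ so that all the other expressions are nonzero. By continuity, we can also ensure that $\langle\xi,U_{\zeta^l}(x)\rangle\ne0$ for every $l$. Set

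$$\phi^{i,l}=2\operatorname{Re}\big(w_{i,l}\,\chi E_{R\cdot\zeta_i^l}\big)\mathbf e_{j_i},\qquad w_{1,l}=\frac{R^{(k-1)\alpha}}{2c_\chi\langle\xi,U_{\zeta^l}(x)\rangle},\qquad w_{i,l}=1\quad(i>1).$$

Expand the real parts and use (16). Only two conjugate terms survive, and only when all the $l_i$ are equal. Hence

$$\langle\xi,\Phi_k^x(\phi^{1,l_1},\dots,\phi^{k,l_k})\rangle\to\mathbb 1_{\{l_1=\dots=l_k\}}.\qquad\square$$

LEMMA 9. *Let $\mathcal U_k$ be the complex span of the fields $U_\zeta$, over all irreducible families of $k$ frequencies and all labels. Then $\mathcal U_k$ contains every product of length $k$.*

PROOF. We show that, for $U\in\mathcal U_k$, $\tilde U\in\mathcal U_{\tilde k}$ and $\eta\ne0$,

$$\hat\kappa(\eta)\nabla_U\tilde U+\hat\kappa(-\eta)\nabla_{\tilde U}U\in\mathcal U_{k+\tilde k}.\tag{17}$$

By bilinearity, we may take $U=U_\zeta$ and $\tilde U=U_{\tilde\zeta}$, with disjoint index sets $I$ and $\tilde I$. Dilating $\tilde\zeta$ only multiplies $\tilde U$ by a nonzero constant. After a large dilation, we have

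$$\zeta(B)+\tilde\zeta(\tilde B)\ne0\quad\text{unless }B\in\{\varnothing,I\}\text{ and }\tilde B\in\{\varnothing,\tilde I\}.$$

Let $\zeta^s$ be the family on $I\cup\tilde I$ obtained by adding $s\cdot\eta$ to one frequency of $\zeta$ and subtracting it from one frequency of $\tilde\zeta$. It is irreducible for small $s>0$. Its sums over $I$ and $\tilde I$ are $s\cdot\eta$ and $-s\cdot\eta$. Its sums over all other nonempty proper subsets have nonzero limits as $s\to0$.

Consequently, a tree contributes to the limit of $s^\alpha U_{\zeta^s}$ only if one of its subtrees $\tau_i$ has vertex set $I$ or $\tilde I$. These two cases exclude each other. In the first case, the tree is obtained by attaching a tree on $I$ to an arbitrary vertex of a tree on $\tilde I$. The new edge contributes $s^{-\alpha}\hat\kappa(\eta)$. The other factors tend to those of the two trees in (15), whichever vertex is used. By the Leibniz rule, these terms add up to $\hat\kappa(\eta)\nabla_U\tilde U$. The second case gives the other term in (17). Since $\mathcal U_{k+\tilde k}$ has finite dimension, it contains the limit.

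The vectors $(\hat\kappa(\eta),\hat\kappa(-\eta))$ span a nonzero subspace of $\mathbb C^2$ which is invariant under exchange of the coordinates. It is $\mathbb C(1,-1)$ if $\hat\kappa$ is odd, $\mathbb C(1,1)$ if $\hat\kappa$ is even, and $\mathbb C^2$ otherwise. In every case it contains $(1,\varepsilon)$. Thus $U\diamond\tilde U\in\mathcal U_{k+\tilde k}$, and the lemma follows by induction. □

PROOF OF THEOREM 4. Let $k_0$ be as in (11), and put

$$\theta(x)=(V_j^{(r)}(x))_{1\le j\le m,\ 0\le r<k_0}.$$

The closure $\Theta$ of $\theta(G)$ is compact. For $k\le k_0$, the maps $\Phi_k^x$ and the values at $x$ of the products of length $k$ are polynomial functions of $\theta(x)$. They extend continuously to $\Theta$, and (11) persists there.

We apply Theorem 3 with $A=\{u(z_0)\in G\}$ and $\vartheta=\theta(u(z_0))$. The first hypothesis follows from Lemma 6 and Markov's inequality.

For the second, let $\theta\in\Theta$ and $|\xi|=1$. Realize $\theta$ as the derivatives at the origin of polynomial maps. By (11), some product $U$ of these maps, of length $k\le k_0$, satisfies $\langle\xi,U(0)\rangle\ne0$. By Lemma 9, the same is true of some $U_\zeta$ with $k$ frequencies. By Lemma 8, $\langle\xi,\Phi_k^\theta\rangle$ has infinite rank. □

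**5. Applications.** For $\alpha>0$, the Fourier transform of $t_+^{\alpha-1}$ away from the origin is

$$\Gamma(\alpha)|\zeta|^{-\alpha}\exp(-\mathrm i\pi\alpha\operatorname{sgn}(\zeta)/2).$$

For this kernel, $\diamond$ is therefore

$$\begin{cases}\text{the Lie bracket }\nabla_UV-\nabla_VU,&\text{if }\alpha\text{ is an odd integer},\\ \text{the symmetric product }\nabla_UV+\nabla_VU,&\text{if }\alpha\text{ is an even integer},\\ \text{the covariant derivative }\nabla_UV,&\text{otherwise.}\end{cases}\tag{18}$$

The Fourier transform of the heat kernel is $(\mathrm i\zeta_0+\zeta_1^2)^{-1}$. It is neither even nor odd, so $\diamond$ is again the covariant derivative.

5.1. *Volterra and heat equations.* In (2), let $H>0$ and $K(t)=t^{H-1/2}k(t)$, with $k$ Lipschitz and $k(0)=1$. Let $g$ be Hölder continuous, and use the product (18) with $\alpha=H+1/2$. In (3), take the mild solution with a bounded Hölder continuous initial condition, and use the covariant derivative.

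THEOREM 10. *Let $V_0,\dots,V_m$ be smooth vector fields on $\mathbb R^d$ whose derivatives of order at least one are bounded. Let $F$ be $X_T$ in (2) or $u(T,x_0)$ in (3), with $T>0$. Let $\mathcal O$ be the open set on which the products of $V_1,\dots,V_m$ span $\mathbb R^d$.*

*The restriction of the law of $F$ to $\mathcal O$ has a $C^\infty$ density. If $V_1,\dots,V_m$ are bounded and their products span uniformly on $\mathbb R^d$, then (1) holds.*

PROOF. Both equations have the form (9), with $d'=d$ and a scalar kernel, which we also take as $L$. Up to an additive constant, $F$ is then given by (10). The Hölder continuity required in Assumption A1 is classical for these kernels. Assumption A2 holds with $J$ equal to the identity, and with $H=H'=1/4$ in the case of (3). The second assertion is thus Theorem 4 with $G=\mathbb R^d$.

For the first assertion, let $\chi\in C_c^\infty(\mathcal O)$. By compactness, the products span uniformly on the support of $\chi$. By Theorem 4, the variables $\chi(F)(\det\gamma_F+\epsilon)^{-1}$, $\epsilon>0$, are bounded in $\mathbb D^\infty$. Hence $\chi(F)\gamma_F^{-1}$ has its entries in $\mathbb D^\infty$. For $Y\in\mathbb D^\infty$ and $f\in C_b^\infty$, integration by parts gives

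$$\mathbb E[\partial_if(F)\chi(F)Y]=\mathbb E\big[f(F)\,D^*\big(\chi(F)Y(\gamma_F^{-1}DF)_i\big)\big],$$

where $D^*$ is the divergence. The new weight is again of the form $\tilde\chi(F)\tilde Y$, with $\tilde\chi\in C_c^\infty(\mathcal O)$ and $\tilde Y\in\mathbb D^\infty$. By iteration,

$$|\mathbb E[\partial^\beta f(F)\chi(F)]|\le C_\beta\|f\|_\infty$$

for every multi-index $\beta$. The measure $\chi(x)\mathbb P(F\in dx)$ therefore has a rapidly decreasing Fourier transform, and so a smooth density. □

We call an affine subspace $x+E$ *invariant* if $V_j(x+E)\subset E$ for $1\le j\le m$. The case $E=\{0\}$ is allowed.

COROLLARY 11. *In Theorem 10, assume that $V_1,\dots,V_m$ are real analytic and, in the case of (2), that $H-1/2$ is not an integer. Then the complement of $\mathcal O$ is the union of the proper invariant affine subspaces. Moreover, the following are equivalent.*

1. *There is no proper invariant affine subspace.*
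2. *For every drift and all initial data, $F$ has a $C^\infty$ density on $\mathbb R^d$.*
3. *For $V_0=0$ and all constant initial data, $F$ has a density.*

PROOF. If $x+E$ is invariant, then every product maps $x+E$ into $E$. So $x\notin\mathcal O$ when $E\ne\mathbb R^d$.

Conversely, let $\mathcal A$ be the real span of the products, and put $E=\{U(x):U\in\mathcal A\}$. We have the identity

$$U^{(r+1)}[U_1,\dots,U_{r+1}]=\nabla_{U_{r+1}}\big(U^{(r)}[U_1,\dots,U_r]\big)-\sum_{i=1}^rU^{(r)}[U_1,\dots,\nabla_{U_{r+1}}U_i,\dots,U_r].$$

By induction, $U^{(r)}[U_1,\dots,U_r]\in\mathcal A$ whenever $U,U_1,\dots,U_r\in\mathcal A$. Hence $V_j^{(r)}(x)$ maps $E^r$ into $E$ for all $r\ge0$. By analyticity, $x+E$ is invariant, and it is proper if $x\notin\mathcal O$.

Statement 1 now implies statement 2 by Theorem 10, and statement 2 implies statement 3. Finally, suppose that $x+E$ is invariant, $V_0=0$ and the initial data equal $x$. All Picard iterates take their values in $x+E$, and so does $F$. Thus statement 3 implies statement 1. □

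REMARK 12. Take $m=1$ and $V_1(x)=(1,x_1,\dots,x_{d-1})$. The fields $U_1=V_1$ and $U_{i+1}=\nabla_{U_i}V_1$, $i<d$, form a triangular basis at every point. Hence the first $d$ iterated stochastic convolutions of a single noise have a smooth joint density, for the heat kernel and for every $H$ as in Corollary 11. For $K=1$, they are Hermite polynomials in $W_T$ and lie on a curve.

REMARK 13. One cannot simply allow $V_0$ in the products. In (3), take $m=1$, coordinates $(a,b,c)$ on $\mathbb R^3$, zero initial data and

$$V_1=(1,c,0),\qquad V_0=\big(0,\ a,\ 1+e^{-a^2-c^2}\sin(b-ac)\big).$$

The first component $a$ solves the linear heat equation with additive noise. By substitution and uniqueness, $b=ta$ and $c=t$. The solution thus stays on the surface $b=ac$. At every point of this surface, however, the three vectors

$$V_1,\qquad V_0'V_1=(0,1,0),\qquad V_0'V_0'V_1=(0,0,e^{-a^2-c^2})$$

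span $\mathbb R^3$.

5.2. *Delay equations and their Euler approximation.* Let $r>0$, and let $X=\psi$ on $[-r,0]$, where $\psi$ is deterministic and Hölder continuous. We consider two equations in $\mathbb R^d$:

$$dX_t=\sum_{j=0}^mV_j\Big(X_t,\int_{[-r,0)}\nu(ds)X_{t+s}\Big)\,dW^j_t,\tag{19}$$

$$dX_t=\sum_{j=0}^mV_j\Big(\int_{[-r,0]}X_{t+s}\,\nu(ds)\Big)\,dW^j_t.\tag{20}$$

In (19), $\nu$ is an arbitrary finite matrix-valued signed measure, and the products are the Lie brackets with respect to the first variable.

Equation (20) is the system version of the equation of [9]. There $\nu$ is a finite measure, and we assume that

$$\nu([-t,0])\sim c\,t^\beta\quad\text{as }t\downarrow0,\qquad c>0,\ \beta\ge0.$$

The product is given by (18) with $\alpha=\beta+1$. An atom at zero corresponds to $\beta=0$. A density which is continuous and positive at zero corresponds to $\beta=1$.

THEOREM 14. *In either equation, let $V_0,\dots,V_m\in C_b^\infty$, and suppose that the products span uniformly on the whole space. Then $X_T$ satisfies (1) for every $T>0$, and it has a $C^\infty$ density.*

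PROOF. By the stochastic Fubini theorem,

$$\int\nu(ds)X_{t+s}=\int\nu(ds)\,\psi((t+s)\wedge0)+\int_0^t\nu([-(t-y),0])\,dX_y.$$

The first term on the right is Hölder continuous in $t$.

For (20), let $u$ be the left side. It solves (9) with $K(t)=\nu([-t,0])\,\mathrm{Id}$. Assumption A2 holds for $K$ with $H=\beta+1/2$, $\kappa(t)=t_+^\beta$ and $J=c\,\mathrm{Id}$. The factor $c$ only multiplies each product by a nonzero constant.

For (19), let $u$ be the pair of arguments of $V_j$. The kernel has the two blocks $\mathrm{Id}$ and $\nu([-t,0))$, and the second tends to zero as $t\downarrow0$. We take $H=1/2$, $\kappa=\mathbb 1_{\{t>0\}}$ and $Jv=(v,0)$.

In both cases $K$ has bounded variation, so its translates are Hölder continuous in $L^1\cap L^2$. Finally, $X_T-\psi(0)$ is given by (10) with $L=\mathbb 1_{\{t>0\}}$ and $H'=1/2$. Theorem 4 gives (1), and smoothness follows as in Theorem 10. □

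We return to the approximation problem. Let $h$ divide $r$, and put $\eta(s)=h\lfloor s/h\rfloor$. The Euler scheme for (20) is defined by $\bar X=\psi$ on $[-r,0]$ and

$$d\bar X_t=\sum_{j=0}^mV_j\Big(\int_{[-r,0]}\bar X_{\eta(t)+\eta(s)}\,\nu(ds)\Big)\,dW^j_t.$$

Theorem 13 of [9], extended to systems in Remark 14 of that paper, states the following. If $\psi\in C^1$, the coefficients are in $C_b^\infty$ and $X_T$ satisfies (1), then the weak error is $O(h)$ for every bounded measurable test function. Theorem 14 supplies the nondegeneracy hypothesis.

COROLLARY 15. *For equation (20), let the assumptions of Theorem 14 hold and let $\psi\in C^1$. Then, for every bounded measurable $f$,*

$$|\mathbb Ef(X_T)-\mathbb Ef(\bar X_T)|\le C_fh.$$
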